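# Chaotic and time-periodic solutions to the cubic conformal wave equation on $\mathbb S^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the real cubic conformal wave equation on the Einstein cylinder $\mathbb R\times\mathbb S^3$ is chaotic at arbitrarily small amplitude: every $C^\infty$ neighbourhood of zero contains a compact invariant set with positive topological entropy. We also show that, along a sequence of periods $\mathcal T\to\infty$, the equation has at least $\exp(\mathcal T^c)$ geometrically distinct small smooth solutions of period $\mathcal T$. The proof starts from a transverse homoclinic orbit of a resonant system and builds longer and longer approximate periodic solutions by concatenation. At each scale we retain only solutions that leave the other modes in nearly the same state, and we show that this selection costs little entropy. No computer assistance is used.

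## 1. Introduction

### 1.1. The model

Let $\phi$ be a real scalar field on the Einstein cylinder satisfying
$$\partial_t^2\phi-\Delta_{\mathbb S^3}\phi+\phi+\phi^3=0. \tag{1.1}$$
Smooth data give global smooth solutions. All solutions of the linearised equation are $2\pi$-periodic, so waves do not disperse. For this reason (1.1) is a standard model for nonlinear waves in anti-de Sitter spacetime [BCE+].

Ficek and Maliborski found numerically that the time-periodic solutions of (1.1) form an intricate web of trunks and branches [FM1]. In [FM2] they proved, with computer assistance, that three large solutions share the frequency $23/8$. Their work raises two questions. How many periodic solutions can have a common period? Is the complexity of the set of periodic solutions accompanied by chaotic dynamics?

### 1.2. Main result

Recall that a flow on a compact metric space has topological entropy $h_{\rm top}\ge h$ if, for some $\delta>0$ and arbitrarily large $t$, there are $e^{ht}$ orbits any two of which are $\delta$ apart at some time in $[0,t]$.

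**Theorem 1.** *There are constants $c>0$ and $C_s$, $s\in\mathbb N$, with the following property. For every sufficiently small $\varepsilon>0$, the flow of (1.1) has a compact invariant set $\mathcal K_\varepsilon\subset C^\infty(\mathbb S^3)^2$ on which*
$$\sup_{t\in\mathbb R}\|(\phi,\partial_t\phi)(t)\|_{H^s\times H^s}\le C_s\varepsilon\quad\text{for all }s, \tag{1.2}$$
*and*
$$h_{\rm top}(\mathcal K_\varepsilon)\ge c\,\varepsilon^2|\log\varepsilon|^{-4}.$$

**Theorem 2.** *For every sufficiently small $\varepsilon>0$ there is a sequence $\mathcal T_k\to\infty$ such that (1.1) has at least $\exp(\mathcal T_k^{\,c})$ smooth $\mathcal T_k$-periodic solutions satisfying (1.2). No two of them are related by an isometry of the cylinder and a change of sign.*

By the variational principle and Sinai's theorem (see [Wa]), $\mathcal K_\varepsilon$ carries an ergodic measure for the time-one map which has a Bernoulli shift as a factor. Typical solutions for this measure stay small in every Sobolev norm for all time and are not almost periodic.

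The solutions constructed here are not spherically symmetric, and we do not settle the corresponding questions in that class. We do not claim that the periods $\mathcal T_k$ are minimal, or that $\mathcal K_\varepsilon$ contains a full horseshoe.

### 1.3. Previous work

Small periodic solutions of (1.1) were constructed by Chatzikaleas and Smulevici [CS] and by Berti, Langella and Silimbani [BLS]. The solutions of [FM2] lie outside this perturbative regime.

The closest results on chaos concern finite time intervals. Giuliani, Guardia, Martín and Pasquali [GGMP] found horseshoes in resonant normal forms of the cubic wave and beam equations on $\mathbb T^2$, and showed that true solutions follow them for long but finite times. Baldi, Giuliani, Guardia and Haus [BGGH] did the same for the Kirchhoff equation.

As pointed out in [GGMP], such a horseshoe has infinitely many elliptic normal directions and need not persist in the full equation. Results valid for all time have mostly been obtained by adding dissipation, which makes these directions hyperbolic [HM1, BC]. We know of no earlier proof of positive entropy for (1.1).

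### 1.4. Novel aspects

Each homoclinic excursion radiates a little energy into the elliptic modes. Along an arbitrary sequence of excursions, nothing prevents this energy from accumulating. We therefore select the sequences.

Suppose that we have exponentially many approximate periodic solutions, each making $L$ excursions. If the radiation occupies far fewer than $L$ modes, the pigeonhole principle gives almost as many solutions, on the exponential scale, with nearly equal initial data. These can be concatenated in any order and corrected. The resulting hierarchy of words resembles the construction of Hahn and Katznelson [HK]. The correction is a Galerkin–Newton step with exclusion of parameters, in the tradition of [CW, BB].

Two further difficulties must be resolved.

* The linearised operator must be inverted, with polynomial bounds, along arbitrarily long words. We use rotating waves, so that both neutral directions come from exact symmetries. We then find a parameter in which all small eigenvalues are monotone, although the energy in the rotating frame is indefinite.
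* The linear frequencies have constant gaps, so radiation can move resonantly to higher modes. We confine it by frequency cut-offs which almost commute with the linearised operator. They come from a normal form of the type used in [BGMR]. The conformal algebra shows that this normal form has few enough parameters to be included in the pigeonhole argument.

### 1.5. Outline

Section 2 reduces both theorems to an inductive statement, Theorem 4. Section 3 treats the resonant system by Melnikov's method, as is done for other equations in [GGMP, BGGH]. Section 4 contains the operator estimates, and Section 5 carries out the induction.

## 2. Framework and strategy of the proof

### 2.1. Preliminaries

Regard $\mathbb S^3$ as the unit sphere of $\mathbb C^2$, with measure of total mass one. The operator $A=\sqrt{1-\Delta}$ equals $n$ on spherical harmonics of degree $n-1$. Define $J$ by $(e^{i\vartheta J}f)(z)=f(e^{i\vartheta}z)$.

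Fix a large integer $p$ and put $\ell=10p$, $n_0=\ell+1$. Let $\mathcal X$ be the space of complex $L^2$ functions with
$$f(e^{i\pi/p}z_1,z_2)=f(e^{i\pi/\ell}z)=-f(z),\qquad f(z_2,z_1)=f(z).$$
These symmetries are preserved by $A$, $J$, complex conjugation and triple products. The joint eigenvalues on $\mathcal X$ have the form
$$J=j\ell,\qquad A=|j|\ell+1+2d,\qquad j\text{ odd},\quad d\ge0. \tag{2.1}$$

Let $V$ be the eigenspace with $j=1$, $d=0$, and let $\Pi_V$ be the orthogonal projection onto it. If $f_j$, $|j|\le2$, is the monomial $z_1^{(5+2j)p}z_2^{(5-2j)p}$ normalised in $L^2$, then $V$ has the orthonormal basis
$$e_0=f_0,\qquad e_1=\frac{f_1+f_{-1}}{\sqrt2},\qquad e_2=\frac{f_2+f_{-2}}{\sqrt2}.$$
Set
$$K=A-\frac{n_0}{\ell}J,\qquad B=\frac A{n_0}+\kappa K,\qquad \kappa=\frac3{\sqrt{10}}.$$
The operator $K$ has integer spectrum on $\mathcal X$. On $V$ we have $K=0$ and $B=1$.

Let $\mu=\varepsilon^{-2}$. For a bounded parameter $\varpi=(\lambda,\sigma)$ define
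$$D=(\mu+\sigma)K-\lambda B=aA-bJ,$$
where
$$a=\mu+\sigma-\lambda(n_0^{-1}+\kappa),\qquad b=\frac{n_0}\ell(\mu+\sigma-\kappa\lambda).$$
The substitution
$$A^{1/2}\phi+iA^{-1/2}\partial_t\phi=\sqrt{8n_0^2/(3a)}\;e^{-ibJ\tau}Z(\tau),\qquad \tau=t/a, \tag{2.2}$$
turns (1.1) into
$$\mathcal R(Z):=i\dot Z-DZ-F(Z)=0,\qquad F(Z)=\tfrac83n_0^2A^{-1/2}\big(A^{-1/2}\operatorname{Re}Z\big)^3. \tag{2.3}$$
For $\psi\in V$ one has $\Pi_VF(\psi)=\Pi_V(|\psi|^2\psi)$. The *resonant system* on $V$ is
$$i\dot\psi+\lambda\psi=\Pi_V(|\psi|^2\psi). \tag{2.4}$$

### 2.2. Functional setting

We treat $\mathcal X$ as a real Hilbert space, with $\langle f,g\rangle=\operatorname{Re}\int f\bar g$ and norm $\|\cdot\|$. For $T$-periodic functions put
$$(f,g)=\int_0^T\langle f,g\rangle\,d\tau,\qquad \|f\|_T^2=(f,f),\qquad \|f\|_{C^r}=\max_{j\le r}\sup_\tau\|\partial_\tau^jf\|.$$
Let $\Pi_N$ be the projection onto $A\le N$, and $\Pi_N^\perp=I-\Pi_N$. We say that $f$ has *frequency at most $N$* if $f=\Pi_Nf$. The linearisation of (2.3),
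$$\mathcal L=i\partial_\tau-D-F'(Z),$$
is symmetric for $(\cdot,\cdot)$.

We complexify $\mathcal X$ by treating $Z$ and $\bar Z$ as independent. A family is *analytic* on a complex parameter domain if it is holomorphic there with values in the complexification and is $\mathcal X$-valued for real parameters. Bounds for such families refer to the whole domain unless the parameter is said to be real.

Constants are chosen in the following order:

1. the integer $p$;
2. the absolute integer $\gamma$ of Lemma 7, and $r=2\gamma+3$;
3. a large even integer $\rho$;
4. a small $\varepsilon$.

Except in the proofs of Theorems 1 and 2, the letters $C,c$, also when they occur in exponents, denote positive constants depending at most on $p$ and $r$.

Let $N_0$ be the largest even integer not exceeding $|\log\varepsilon|^4$, and set
$$N_{k+1}=N_k^\rho,\qquad \eta_k=\exp(-N_k^{1/4}),\qquad \eta_{-1}=\eta_0.$$
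Then $\varepsilon\le\eta_0\le2\varepsilon$. For small $\varepsilon$, the number $\eta_k$ is less than any fixed negative power of $N_{k+2}$, uniformly in $k$.

### 2.3. Proof of the main result

The starting point is a family of approximate solutions of (2.4), indexed by binary words.

**Proposition 3.** *If $p$ is large, there is a complex disc $\mathbb U$ with real centre such that the following holds for all large $N_0$. There are a number $P\in[cN_0,CN_0]$ and, for every even $L$ and $w\in\{0,1\}^L$, a smooth $PL$-periodic function $\psi_w$ with values in $V$, analytic in $\lambda\in\mathbb U$, with these properties.*

*(a) The functions $\psi_w$ and $\partial_\lambda\psi_w$ are bounded by $C$ in $C^{r+2}$. The error of $\psi_w$ in (2.4) and its $\lambda$-derivative are $O(e^{-cN_0})$ in $C^{r+1}$.*

*(b) On $[jP,(j+1)P]$, the function $\psi_w$ depends only on $w_j$ and the parity of $j$, up to translation. For real $\lambda$ and $w\ne w'$ we have $\sup_\tau\|\psi_w-\psi_{w'}\|\ge c$.*

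*(c) For real $\lambda$, the vectors $\xi_1^0=\dot\psi_w$ and $\xi^0_2=iJ\psi_w$ have Gram matrix at least $c$ at every time, and $\partial_\lambda|\psi_w|^2\le1.43$ pointwise on $\mathbb R\times\mathbb S^3$.*

To remove the kernel of $\mathcal L$ caused by time translation and rotation, we use
$$\hat{\mathcal L}h=\mathcal Lh+\sum_{j=1}^2(h,\xi_j^0)\xi_j^0.$$

**Definition.** Write $N=N_k$. A *stage of order $k$* consists of:

* a polydisc $\mathbb D\subset\mathbb U\times\{|\sigma|<1\}$ with real centre and radius $1/N_{k+1}$;
* an even integer $L\le N^{20}$ and a set $\mathcal W\subset\{0,1\}^L$;
* for each $w\in\mathcal W$, a smooth function $Z_w$ of period $T=PL$ and frequency at most $N$, analytic in $\varpi\in\mathbb D$.

We require the following on $\mathbb D$.

(i) $\|\mathcal R(Z_w)\|_{C^r}\le\eta_k$.

(ii) $\|A^s\partial_\varpi^\alpha(Z_w-\psi_w)\|_{C^r}\le\sum_{j=0}^kN_j^s\eta_{j-1}^{1/2}$ for all $s\ge0$ and $|\alpha|\le1$.

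(iii) $|e^{iT(ja-mb)}-1|\ge N^{-9}$ for all integers $j\ne0$ and $m$ with $|j|,|m|\le N^2$.

(iv) If $k\ge1$ and $\varpi$ is real, the operator $\hat{\mathcal L}$ at $Z_w$ satisfies, for all $T$-periodic $h$,
$$\|\Pi_{\sqrt N}h\|_T\le2N^\gamma\|\Pi_{2\sqrt N}\hat{\mathcal L}h\|_T+\tfrac14\|h\|_T.$$

Note that $T\le N^{22}$. The right side of (ii) is bounded in terms of $s$ and $\rho$, and it is at most $\frac12\varepsilon^{1/3}$ for $s=2$. Multiples such as $\frac14\mathbb D$ denote concentric polydiscs.

**Theorem 4.** *For $\rho$ large and $\varepsilon$ small there is a stage of order $0$ with $L=N_0^{20}$ and $\mathcal W=\{0,1\}^L$. Moreover, a stage of order $k$ has successors of order $k+1$, with $\mathbb D'\subset\frac14\mathbb D$, of the following two kinds.*

*(A) If $L=N_k^{20}$, there is a successor with $L'=N_{k+1}^{20}$ whose words are concatenations of words of $\mathcal W$, and*
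$$|\mathcal W'|\ge\tfrac12\big(e^{-N_k^{18}}|\mathcal W|\big)^{L'/L}.$$

*(B) If $k\ge1$ and $\varpi^*\in\frac1{16}\mathbb D$ is real, there is a successor with $L'=L$, $\mathcal W'\subset\mathcal W$ and $|\mathcal W'|\ge(1-N_{k+1}^{-1})|\mathcal W|$, such that $b$ has the same value at $\varpi^*$ and at the centre of $\mathbb D'$.*

*Proof of Theorem 1.* Apply (A) repeatedly. The polydiscs shrink to a real point, which we fix. Since
$$\frac{\log|\mathcal W_{k+1}|}{L_{k+1}}\ge\frac{\log|\mathcal W_k|}{L_k}-2N_k^{-2},$$
we have $|\mathcal W_k|\ge2^{L_k/2}$ for all $k$.

For $j>k$, every word of $\mathcal W_j$ consists of $L_j/L_k$ blocks from $\mathcal W_k$. By counting, at least $2^{L_k/2}$ different blocks occur. The set of blocks that occur decreases with $j$, so at least $2^{L_k/2}$ of them occur for every $j$.

Take such a block $w$. For each $j$, translate a function of stage $j$ so that this block occupies $[0,PL_k]$. By (i), (ii) and the Arzelà–Ascoli theorem, a subsequence converges locally uniformly in time to a solution of (2.3) on $\mathbb R$. This solution is bounded in every $H^s$, uniformly in $\varepsilon$, $k$ and $w$, and is therefore smooth. On $[0,PL_k]$ it is within $\varepsilon^{1/3}$ of $\psi_w$. Formula (2.2) gives a solution of (1.1) satisfying (1.2).

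Let $\mathcal K_\varepsilon$ be the set of data of all solutions satisfying (1.2). It is compact and invariant, and its topology is given by the $H^{1/2}\times H^{-1/2}$ norm. The rotation in (2.2) is an isometry and is the same for all our solutions. By Proposition 3(b), $\mathcal K_\varepsilon$ therefore contains $2^{L_k/2}$ orbits which are $c\varepsilon$-separated on $[0,aPL_k]$. Hence
$$h_{\rm top}(\mathcal K_\varepsilon)\ge\frac{\log2}{2aP}\ge c\,\varepsilon^2|\log\varepsilon|^{-4}.\qquad\square$$

*Proof of Theorem 2.* Stop the preceding construction at order $k\ge1$. On the real part of $\frac1{16}\mathbb D$, the number $b$ ranges over an interval of length at least $c/N_{k+1}$. We can thus choose $\varpi^*$ there with $bPL_kN_{k+1}\in2\pi\mathbb Z$.

Apply (B) with this point, and then repeatedly with the centres of the new polydiscs. At least half of the words survive all the steps. In the limit they give $PL_k$-periodic solutions of (2.3), at one common parameter with the chosen value of $b$.

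The corresponding fields satisfy (1.2), are $c\varepsilon$-separated, and have period $\mathcal T_k=aPL_kN_{k+1}$. They are uniformly smooth, and the isometry group of the cylinder modulo translation by $\mathcal T_k$ is covered by $O(\mathcal T_k)$ balls of any fixed radius. So each orbit of this group contains at most $C(\varepsilon)\mathcal T_k$ of the fields, and the same holds when changes of sign are included. This leaves at least $2^{N_k^{20}/2}/(C(\varepsilon)\mathcal T_k)$ inequivalent solutions. Since $\mathcal T_k\le N_k^{\rho+22}$ for large $k$, the theorem follows. $\square$

## 3. The resonant system

### 3.1. Reduction to a pendulum and a rotor

Put $\lambda=0$ for now, and write
$$\psi=\ell^{-1/4}\sum_{j=0}^2\sqrt{I_j}\,e^{-i\theta_j}e_j.$$
Then (2.4) becomes $\dot\theta=\partial_I\mathcal E$, $\dot I=-\partial_\theta\mathcal E$, with
$$\mathcal E=\frac1{2\sqrt\ell}\int\Big|\sum_j\sqrt{I_j}\,e^{-i\theta_j}e_j\Big|^4.$$

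The variable $|z_1|^2$ is uniformly distributed on $[0,1]$, and $|f_j|^2$ is a beta density concentrated at $u_j=\frac12+\frac j5$. Stirling's formula gives, as $p\to\infty$,
$$\sup|f_j|^2\sim\sqrt{\frac{\ell}{2\pi u_j(1-u_j)}},\qquad \int|f_j|^4\sim\frac{\sup|f_j|^2}{\sqrt2}.$$
For $i\ne j$, the quantity $\sup|f_if_j|$ is exponentially small. In particular,
$$\sup|e_j|^2\Big/\int|e_j|^4\longrightarrow\sqrt2. \tag{3.1}$$

The integral $\int f_if_j\bar f_k\bar f_l$ vanishes unless $i+j=k+l$. In that case it is positive and equals $\ell^{O(1)}e^{-\ell\mathsf d}$, where
$$\mathsf d=2\mathsf s\Big(\frac{u_i+u_j}2\Big)-\frac{\mathsf s(u_i)+\mathsf s(u_j)+\mathsf s(u_k)+\mathsf s(u_l)}2,$$
and $\mathsf s(u)=-u\log u-(1-u)\log(1-u)$.

The terms with $\{i,j\}=\{k,l\}$ contribute $\frac12\mathsf GI\cdot I$ to $\mathcal E$, and $\mathsf G$ converges to a positive diagonal matrix. Up to exchanging the pairs and reversing all signs, the other terms are the following.

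| $\{i,j\}$ | $\{k,l\}$ | $\mathsf d$ |
|---|---|---|
| $\{1,-1\}$ | $\{0,0\}$ | $0.082\ldots$ |
| $\{0,2\}$ | $\{1,1\}$ | $0.101\ldots$ |
| $\{2,-1\}$ | $\{0,1\}$ | $0.226\ldots$ |
| $\{2,-2\}$ | $\{0,0\}$ | $0.368\ldots$ |
| $\{2,-2\}$ | $\{1,-1\}$ | $0.450\ldots$ |

Let $k_1=(-2,2,0)$, $k_2=(1,-2,1)$ and $x_i=k_i\cdot\theta$. The angles of the first two rows are $x_1$ and $x_2$, and the other angles are integer combinations of these.

Put $I^*=\mathsf G^{-1}(1,1,1)$. Denote by $\nu^2$ and $\delta\nu^2$ the coefficients of $\cos x_1$ and $\cos x_2$ at $I=I^*$. By the table, $\delta\to0$, $\nu=o(\delta)$, and the last three rows contribute $o(\delta\nu^2)$.

Set $I=I^*+\nu(y_1k_1+y_2k_2)$. In the time $\nu\tau$, the variables $(x,y)$ evolve by the Hamiltonian
$$\mathsf h=\tfrac12\mathsf My\cdot y+\cos x_1+\delta\cos x_2+o(\delta),\qquad \mathsf M_{ij}=\mathsf Gk_i\cdot k_j. \tag{3.2}$$
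The remainder is uniform on complex neighbourhoods of bounded sets. The matrix $\mathsf M$ has a positive definite limit, and $\mathsf g=\mathsf M_{12}/\mathsf M_{11}$ has a nonzero limit. The remaining angle satisfies $\dot\theta_0=1+O(\nu)$.

### 3.2. Construction of the profiles

*Proof of Proposition 3.* In the canonical variables $(x_1,\tilde y_1)$ and $(\tilde x_2,y_2)$, where $\tilde y_1=y_1+\mathsf gy_2$ and $\tilde x_2=x_2-\mathsf gx_1$, we have
$$\mathsf h=\Big(\tfrac12\mathsf M_{11}\tilde y_1^2+\cos x_1\Big)+\frac{\det\mathsf M}{2\mathsf M_{11}}y_2^2+\delta\cos(\tilde x_2+\mathsf gx_1)+o(\delta).$$
The pendulum has the separatrix $\mathsf x(s)=4\arctan e^{\sqrt{\mathsf M_{11}}s}$, which goes from $0$ to $2\pi$.

We use Melnikov's theorem for two degrees of freedom [HM2]. On an energy level where the rotor has frequency $\omega\ne0$, the hyperbolic periodic orbits over the saddles persist. The distance between their unstable and stable manifolds, divided by $\delta$, converges to a nonzero multiple of
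$$\vartheta\longmapsto\operatorname{Im}\Big(e^{i\vartheta}\int_{\mathbb R}\mathsf g\,\mathsf x'(s)\,e^{i\mathsf g\mathsf x(s)+i\omega s}ds\Big).$$
Simple zeros of this function give transverse intersections. The convergence holds with derivatives in $\vartheta$ and $\omega$, since local invariant manifolds depend analytically on the Hamiltonian.

For the limiting matrix $\mathsf M$, the integral is the Fourier transform of a nonzero exponentially decaying function. It is analytic in $\omega$, so it is nonzero at some $\omega_0>0$. Thus, for large $p$, the system (3.2) has an analytic family of hyperbolic periodic orbits with transverse homoclinic orbits. We parametrise it by the frequency $\omega$ of the periodic orbit, near $\omega_0$.

As functions of the phase $s=\nu\omega\tau$, these orbits have $s$- and $\omega$-derivatives bounded on $\mathbb R$, uniformly in $p$. Indeed, the intersection point converges in $C^1$ as a function of $\omega$, and the exponential approach to the periodic orbit is uniform. The same holds for the $\omega$-derivative of the asymptotic phase shift $\Delta_1$ below.

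Lift these orbits to solutions $e^{-i\Omega\tau}\Psi(\nu\omega\tau)$ and $e^{-i\Omega\tau}\Phi(\nu\omega\tau)$ in $V$, where $\Omega$ is the mean of $\dot\theta_0$ along the periodic orbit. Then $\Psi$ is $2\pi$-periodic and $\Omega(\omega)=1+O(\nu)$ in $C^1$. Along the homoclinic orbit, $\theta_1-\theta_0$ increases by $\pi$. Let $\iota$ be the symmetry of (2.4) which reverses the sign of the coefficient of $e_1$. With analytic $\Delta_1(\omega)$ and $\Delta_2(\omega)$,
$$\Phi(s)-\Psi(s)\to0\quad(s\to-\infty),\qquad \Phi(s)-e^{i\Delta_2}\iota\Psi(s+\Delta_1)\to0\quad(s\to+\infty),$$
at an exponential rate.

Put $P=2\pi N_0/(\nu\omega_0)$. Determine $q(\lambda)$ and $\omega(\lambda)$ from
$$q\nu\omega P=2\pi N_0-\Delta_1(\omega),\qquad \lambda=q\Omega(\omega)-\Delta_2(\omega)/P.$$
As $N_0\to\infty$, these equations become $q\omega=\omega_0$, $\lambda=q\Omega(\omega)$. They therefore have an analytic solution on a small disc $\mathbb U$ about $\Omega(\omega_0)$, independent of $N_0$. The numbers $q$, $q'$ and $-\omega'/\omega_0$ are as close to $1$ as we wish if $p$ is large, $\mathbb U$ is small and $N_0$ is large.

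Write $s(\tau)=(2\pi N_0-\Delta_1)\tau/P$. By scaling and phase invariance, the functions
$$\psi^{(\alpha)}(\tau)=\sqrt q\,e^{-i\Delta_2\tau/P}\Phi(s(\tau)-2\pi\alpha),\quad\alpha=0,1,\qquad \psi_-(\tau)=\sqrt q\,e^{-i\Delta_2\tau/P}\Psi(s(\tau))$$
solve (2.4). Both $\psi^{(\alpha)}$ are asymptotic to $\psi_-(\tau)$ in the past and to $\iota\psi_-(\tau-P)$ in the future.

Modify $\psi^{(\alpha)}$ by $O(e^{-cN_0})$ so that it equals these asymptotes near $-P/2$ and $P/2$ respectively, and call the result $\hat\psi^{(\alpha)}$. Define
$$\psi_w(\tau)=\iota^j\hat\psi^{(w_j)}(\tau-jP-P/2),\qquad jP\le\tau\le(j+1)P.$$
The $\lambda$-derivatives of $s(\tau)$ and $\Delta_2\tau/P$ are bounded for $|\tau|\le P$. This gives (a), after shrinking $\mathbb U$. Property (b) holds because $\Phi$ is not periodic. The vectors $\dot\psi_w$ and $i\psi_w$ are uniformly independent because the rotor never stops.

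It remains to estimate $\partial_\lambda|\psi_w|^2$. We have $I-I^*=O(\nu)$, $\partial_\lambda I=O(\nu)$ and $\partial_\lambda(\theta_i-\theta_j)=O(1)$, uniformly in $p$. Since $\sup|e_ie_j|\to0$ for $i\ne j$,
$$\partial_\lambda|\psi_w|^2=q'\ell^{-1/2}\sum_jI_j^*|e_j|^2+o(1).$$
Here $\ell^{-1/2}I_j^*\sim1/\int|e_j|^4$. By (3.1), the right side is at most $\sqrt2\,q'+o(1)$, which is less than $1.43$. $\square$

From now on $p$ is fixed.

### 3.3. Bounds for the linearised resonant system

Let $\lambda$ be real, $\psi=\psi_w$ and $T=PL$. Put
$$Q_0=\Pi_VF'(\psi)|_V,\qquad \mathcal L_0=i\partial_\tau+\lambda-Q_0.$$

**Lemma 5.** *Let $v:\mathbb R\to V$ and $\beta:\mathbb R\to\mathbb R^2$ be $T$-periodic. Suppose that $\beta$ has mean zero and that $\langle v,\xi_j^0\rangle=0$ at all times, $j=1,2$. Then, for every $\mathsf c\in\mathbb R^2$,*
$$\|v\|_T+\|\beta\|_T\le C\big(\|\mathcal L_0v+i\beta\cdot\xi^0\|_T+\|\langle iv,\xi^0\rangle-\mathsf c\|_T\big).$$
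*The constant does not depend on $w$, $L$ or $N_0$.*

*Proof.* Write $f=\mathcal L_0v+i\beta\cdot\xi^0$. We first prove, without using the mean of $\beta$, that
$$\|v\|_T+\|\dot v\|_T+\|\beta\|_T\le C\big(\|f\|_T+\|\langle iv,\xi^0\rangle\|_T\big). \tag{3.3}$$

Consider an exact homoclinic solution on $\mathbb R$ and compactly supported $v,\beta$. At each time, $V$ is the orthogonal sum of the real plane $\Xi$ spanned by $\xi_1^0,\xi_2^0$, the plane $i\Xi$, and a third plane. The third plane represents the normal bundle to the flow in the reduced energy level. By hyperbolicity and transversality, the equation induced on it has an exponential dichotomy on $\mathbb R$, as in [Pa].

The component of $v$ in $i\Xi$ is bounded by $C|\langle iv,\xi^0\rangle|$. This component and $f$ are the only source terms in the equation for the third component, so the dichotomy bounds that component in $L^2$. The $\Xi$-component of the equation then gives $|\beta|\le C(\|f\|+\|v\|)$, and the equation itself bounds $\dot v$. This proves the analogue of (3.3) on $\mathbb R$. It is stable under $C^2$-small changes of $\psi$.

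Within distance $3P/4$ of $jP+P/2$, the function $\psi_w$ is $O(e^{-cN_0})$-close to an exact homoclinic solution. Take a partition of unity $\sum\varphi_j^2=1$ subordinate to these intervals, with $|\dot\varphi_j|\le C/P$. Apply the estimate to $(\varphi_jv,\varphi_j\beta)$ and sum the squares. The error $CP^{-1}\|v\|_T$ is absorbed, and (3.3) follows.

It remains to bound $\mathsf c$. Put $\pi_1=\lambda\partial_\lambda\psi-\psi/2$ and $\pi_2=\ell\,\partial_\lambda\psi$. By (2.4) and homogeneity,
$$\mathcal L_0\pi_j=i\xi_j^0+O(e^{-cN_0}).$$
The numbers $\langle i\xi_k^0,\pi_j\rangle$ are, up to the same error, linear combinations of $\|\psi\|^2$, $\int|\psi|^4$ and their $\lambda$-derivatives. These quantities are conserved and agree for the two letters. Hence $\langle i\xi_k^0,\pi_j\rangle$ is constant up to $O(e^{-cN_0})$, uniformly in $\tau$.

Pairing $f$ with $\pi_j$ and using $\int\beta=0$, we get
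$$\Big|\int_0^T\langle iv,\xi^0_j\rangle\,d\tau\Big|\le C\sqrt T\Big(\|f\|_T+e^{-cN_0}(\|v\|_T+\|\beta\|_T)\Big).$$
Therefore
$$\sqrt T|\mathsf c|\le C\|f\|_T+\|\langle iv,\xi^0\rangle-\mathsf c\|_T+Ce^{-cN_0}(\|v\|_T+\|\beta\|_T).$$
Substitution in (3.3) proves the lemma. $\square$

## 4. Operator estimates

### 4.1. The averaged linearisation

For real $\lambda$ and $\psi=\psi_w$ put
$$Q=F'(\psi),\qquad \bar Q=\frac1{2\pi}\int_0^{2\pi}e^{i\vartheta K}Qe^{-i\vartheta K}d\vartheta.$$

**Lemma 6.** *The projection of $F(\psi)$ onto $\ker K$ is $\Pi_VF(\psi)$. The operator $\bar Q$ preserves $V$ and $V^\perp$ and equals $Q_0$ on $V$. On $V^\perp$,*
$$B-\partial_\lambda\bar Q\ge\tfrac1{50}.$$

*Proof.* By (2.1), the kernel of $K$ consists of $V$ and of modes with $A\ge3n_0$. The function $F(\psi)$ has frequency at most $3\ell+1<3n_0$. This proves the first claim.

With $g=A^{-1/2}h$,
$$\langle Qh,h\rangle=\frac{n_0}2\int(\psi+\bar\psi)^2(g+\bar g)^2.$$
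The integral is rotation invariant, so the average can be computed by applying $e^{-i\vartheta A}$ to both $\psi$ and $g$. Let $g_n$ and $h_n$ denote the components with $A=n$. The surviving terms are $|\psi|^2|g_n|^2$, $\psi^2\bar g_{n_0}^2$, $\psi^2g_n\bar g_{n+2n_0}$ and their conjugates.

The last term has integral zero, because $\psi^2$ has degree $2\ell<2n_0$. In the middle term only $\Pi_Vg$ contributes, by rotation invariance. Thus
$$\langle\bar Qh,h\rangle=\sum_n\frac{2n_0}n\int|\psi|^2|h_n|^2+\operatorname{Re}\int\psi^2\,\overline{\Pi_Vh}^{\,2}.$$
Multiplication by $|\psi|^2$ commutes with $J$, so this form splits over $V\oplus V^\perp$. By Proposition 3(c), $\partial_\lambda\bar Q\le2.86\,n_0/A$ on $V^\perp$.

On the modes (2.1) with $j\ge1$,
$$B=1+(j-1)\Big(\frac\ell{n_0}-\kappa\Big)+2d\Big(\frac1{n_0}+\kappa\Big).$$
If $j=1$ and $d\ge1$, then $B\ge1+2\kappa>2.89$. The same bound holds for $j<0$, where $K\ge2n_0$. If $j\ge3$ and $\ell\ge100$, then $B\ge1$ and $2.86\,n_0/A\le0.96$. $\square$

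### 4.2. Bounds for $\hat{\mathcal L}^{-1}$

Write $N=N_k$ and $N'=N_{k+1}$, and let $\mathbb D$ be the polydisc of a stage of order $k$. Let $w$ be any word of even length $L$ with $T=PL\le N'^{22}$. Let $Z$ be smooth, $T$-periodic, of frequency at most $N$, and analytic on $\frac14\mathbb D$. Assume that, for $|\alpha|\le1$,
$$\|\partial_\varpi^\alpha\mathcal R(Z)\|_{C^1}\le\eta_k^{1/2},\qquad \|A^2\partial_\varpi^\alpha(Z-\psi_w)\|_{C^1}\le\varepsilon^{1/3}. \tag{4.1}$$

**Lemma 7.** *There is an absolute integer $\gamma$ with the following property. Let $\mathcal I\subset\frac14\mathbb D$ be a real segment. Suppose that it has direction $(1,0)$, or that it has direction $(1,\kappa)$ and $Z$ satisfies the inequality in (iv). Then, outside a subset of $\mathcal I$ of measure at most $N'^{-4}$, the operator $\Pi_{N'}\hat{\mathcal L}\Pi_{N'}$ has an inverse of $L^2$ norm at most $G=N'^\gamma$.*

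*Proof.* In this proof all operators are compressed to the range of $\Pi_{N'}$, and a prime on $\mathcal L$, $\xi_j$ or $e$ denotes the derivative along $\mathcal I$. We call a quantity *negligible*, and write $\approx0$, if its modulus or $L^2$ norm is at most $N'^{C_*}/G$ for an absolute constant $C_*$ independent of $\gamma$.

The operators $\hat{\mathcal L}$ form an analytic self-adjoint family with compact resolvent, so their eigenvalues form analytic branches. We will show that every branch $e$ satisfies
$$|e|\le1/G\quad\Longrightarrow\quad e'\ge cT^{-2}. \tag{4.2}$$

This implies the lemma. On $\mathcal I$, each branch varies by at most $CT$, and $\hat{\mathcal L}$ differs from $i\partial_\tau-D$ by an operator of norm at most $CT$. Each spatial mode of $i\partial_\tau-D$ has eigenvalues spaced by $2\pi/T$. So at most $CN'^3T^2$ branches meet $[-1,1]$. By (4.2), each lies in $[-1/G,1/G]$ on a set of measure at most $CT^2/G$. The total is less than $N'^{-4}$ for a large absolute $\gamma$.

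*Step 1: the symmetries.* Let $u$ be an eigenfunction with $\|u\|_T=1$ and $|e|\le1/G$. Put $\xi_1=\dot Z$ and $\xi_2=iJZ$, so that $\xi_j=\xi_j^0+O(\varepsilon^{1/3})$. The two symmetries give
$$\mathcal L\xi_1=\partial_\tau\mathcal R(Z),\qquad \mathcal L\xi_2=iJ\mathcal R(Z),\qquad \langle i\xi_1,\xi_2\rangle=\langle\mathcal R(Z),\xi_2\rangle. \tag{4.3}$$
By (4.1), these quantities and their derivatives along $\mathcal I$ are negligible, uniformly in $\tau$.

Pair the eigenvalue equation with $\xi_1$ and $\xi_2$. The matrix $T^{-1}(\xi_j^0,\xi_l)$ has a bounded inverse, so
$$(u,\xi_j^0)\approx0,\qquad \mathcal Lu\approx0,\qquad e'\approx(\mathcal L'u,u).$$

In the direction $(1,\kappa)$ we have $\mathcal L'=A/n_0+O(1)$. By (iv), $\|\Pi_{\sqrt N}u\|_T\le\frac12$. Hence $e'\ge1$, and (4.2) holds. From now on the direction is $(1,0)$, and
$$\mathcal L'=B-\partial_\lambda Q+O(\varepsilon^{1/3}).$$

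*Step 2: the component in $V$.* Define $K^{-1}$ to be zero on $\ker K$, and set
$$\Lambda=\Pi_V-\mu^{-1}i\,\Pi_VQ\,(iK)^{-1}.$$
At each time write $u=\theta\cdot\xi+\chi$, with $\theta(\tau)\in\mathbb R^2$ chosen so that $v=\Lambda\chi$ is orthogonal to $\xi_1^0$ and $\xi_2^0$. Then $\theta$ is periodic, $\|\theta\|_T+\|\chi\|_T\le C$, and
$$\dot\chi+i\big(D+F'(Z)\big)\chi+\dot\theta\cdot\xi\approx0. \tag{4.4}$$

The operator $\Pi_VQ$ involves only frequencies at most $3\ell+1$. When we differentiate $v$, the second term of $\Lambda$ and the term $\mu K$ of $D$ cancel the contribution to $\Pi_VQ\chi$ of all modes outside $\ker K$. On $\ker K$, Lemma 6 gives $\Pi_VQ=Q_0\Pi_V$. Consequently, up to a negligible term,
$$\|\mathcal L_0v+i\dot\theta\cdot\xi^0\|_T\le C\varepsilon^{1/3}\big(\|\chi\|_T+\|\dot\theta\|_T\big).$$

Next,
$$\partial_\tau\langle iu,\xi_j\rangle=\langle\mathcal Lu,\xi_j\rangle-\langle u,\mathcal L\xi_j\rangle\approx0.$$
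Together with (4.3), this shows that $\langle i\chi,\xi\rangle\approx\mathsf c$ for a constant $\mathsf c\in\mathbb R^2$. Thus $\|\langle iv,\xi^0\rangle-\mathsf c\|_T\le C\varepsilon^{1/3}\|\chi\|_T$, again up to a negligible term. Lemma 5 with $\beta=\dot\theta$ yields
$$\|\Pi_V\chi\|_T+\|\dot\theta\|_T\le C\varepsilon^{1/3}\|\chi\|_T+\text{negligible}. \tag{4.5}$$

Let $\theta_{\rm av}$ be the mean of $\theta$. Then $u=\theta_{\rm av}\cdot\xi+u_1$ with $\|u_1\|_T\le\|\chi\|_T+CT\|\dot\theta\|_T$. Since $(u,\xi^0_j)\approx0$ and $\|u\|_T=1$, we must have $\|u_1\|_T\ge c$. By (4.5), for $\gamma$ large,
$$\|\chi\|_T\ge c/T. \tag{4.6}$$

*Step 3: removing $\theta$.* We have $\mathcal L'\xi_j\approx-\mathcal L\xi_j'$ and $\mathcal L(u+\chi)\approx-i\dot\theta\cdot\xi$. Since $\mathcal L'$ contains no time derivative,
$$\begin{aligned}(\mathcal L'u,u)-(\mathcal L'\chi,\chi)&=\sum_j\big(\mathcal L'\xi_j,\theta_j(u+\chi)\big)\\&\approx-2\sum_j(\xi_j',i\dot\theta_j\chi)-\int_0^T(\dot\theta_1\theta_2-\theta_1\dot\theta_2)\,\partial_\lambda\langle\xi_1,i\xi_2\rangle\,d\tau.\end{aligned}$$
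The last integral is negligible by (4.3) and (4.5). The other term is $O(\varepsilon^{1/3})\|\chi\|_T^2$ plus a negligible term.

*Step 4: averaging.* We have $\partial_\lambda(Q-\bar Q)=[iK,Y]$, where
$$Y=\frac1{2\pi}\int_0^{2\pi}\vartheta\,e^{i\vartheta K}\partial_\lambda(Q-\bar Q)e^{-i\vartheta K}d\vartheta.$$
The operator $Y$ is symmetric, and $AY$, $YA$ and $\dot Y$ are bounded by $C$. Integrate $\partial_\tau\langle Y\chi,\chi\rangle$ over a period and use (4.4). This gives
$$|([iK,Y]\chi,\chi)|\le C\mu^{-1}\|\chi\|_T\big(\|\chi\|_T+\|\dot\theta\|_T\big)+\text{negligible}.$$
We may therefore replace $Q$ by $\bar Q$. Lemma 6, Step 3 and (4.5) give
$$e'\ge\tfrac1{100}\|\chi\|_T^2-\text{negligible}.$$
With (4.6), this proves (4.2) for a large absolute $\gamma$. $\square$

### 4.3. Frequency cut-offs

In the complexification, write $h=(h^+,h^-)$ for the pair $(h,\bar h)$, and let $\Sigma=\operatorname{diag}(1,-1)$. Then
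$$A^{1/2}\Sigma\mathcal LA^{-1/2}=i\partial_\tau+bJ-a\Sigma A-U,\qquad U=\begin{pmatrix}1&1\\-1&-1\end{pmatrix}\mathsf vA^{-1},$$
where $\mathsf v=4n_0^2(A^{-1/2}\operatorname{Re}Z)^2$.

Appendix A provides increasing linear spaces $\mathfrak A_d$ of operators on spherical harmonics with the following properties.

* $\dim\mathfrak A_d\le Cd^{17}$ and $\mathfrak A_d\mathfrak A_{d'}\subset\mathfrak A_{d+d'}$.
* $I,A^{-1}\in\mathfrak A_1$, and multiplication by a polynomial of degree $d$ belongs to $\mathfrak A_{2d}$.
* Every $S\in\mathfrak A_d$ is a sum of components $S_{j,m}\in\mathfrak A_d$ with $[A,S_{j,m}]=jS_{j,m}$, $[J,S_{j,m}]=mS_{j,m}$ and $|j|,|m|\le2d$.

We say that an operator is *localised* in an interval if it is unchanged by multiplication on either side by the corresponding spectral projection of $A$.

**Lemma 8.** *Let $Z_w$ belong to a stage of order $k$, and let $N=N_k$. There is a $T$-periodic $C^1$ family $S=S_w(\tau)$ of $2\times2$ matrices over $\mathfrak A_{CN}$, holomorphic on $\mathbb D$ and with $\|(S-I)A\|\le N^C$, such that the following holds. For $n\ge N^2$, the operator*
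$$X=A^{-1/2}\Big(\Pi_n^\perp+[S,\Pi_n^\perp]\sum_{l<r}(I-S)^l\Big)A^{1/2} \tag{4.7}$$
*satisfies*
$$\|X-\Pi_n^\perp\|\le N^C/n,\qquad \|[\Sigma\mathcal L,X]\|\le N^Cn^{-r}.$$
*Both $X-\Pi_n^\perp$ and the commutator are localised in $[n-CN,n+CN]$.*

*Proof.* Say that a periodic family $R$ of matrices over $\mathfrak A_{CN}$ has *order $-l$* if $RA^l$ and the required $\tau$-derivatives are bounded by $N^C$. We perform $r-1$ steps, each of which uses one derivative. Orders add under multiplication, since each factor shifts $A$ by at most $CN$. Taking components preserves the order. By (ii), $U$ has order $-1$.

Define the derivation
$$\mathcal DS=i\dot S+b[J,S]-a[\Sigma A,S].$$
We construct $S$ and $E$, with $S-I$ and $E$ of order $-1$ and $[A,E]=0$, such that
$$R=\mathcal DS-US+SE$$
has order $-r$. For $S=I$ and $E=0$, it has order $-1$. Suppose that it has order $-l$.

Let $-E_1$ be the sum of the components with $j=0$ of the diagonal entries of $R$. For the other components of these entries, solve
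$$i\dot Y_{j,m}+(mb\mp ja)Y_{j,m}=-R_{j,m}.$$
On $\mathbb D$ we have $T|\operatorname{Im}(mb\mp ja)|\le1$. By (iii), there is a unique periodic solution, and it is bounded by $CTN^9$ times the right side. The same holds for its derivatives. The sum $Y^{\rm d}$ of these solutions has order $-l$.

For the off-diagonal part $R^{\rm o}$, put $Y^{\rm o}=(2a)^{-1}\Sigma R^{\rm o}A^{-1}$. Then
$$\mathcal DY^{\rm o}+R^{\rm o}=i\dot Y^{\rm o}+b[J,Y^{\rm o}]-a\Sigma[A,Y^{\rm o}]$$
has order $-l-1$. No factor $\mu$ appears, because $|b/a|\le2$.

Replace $S$ by $S+Y$, where $Y=Y^{\rm d}+Y^{\rm o}$, and replace $E$ by $E+E_1$. The new remainder is
$$(R+\mathcal DY+E_1)-UY+Y(E+E_1)+(S-I)E_1,$$
which has order $-l-1$. This completes the construction. All the operators commute with the symmetries defining $\mathcal X$, so they act on its complexification.

Put $\tilde S=\sum_{l<r}(I-S)^l$. Write $\equiv$ for equality modulo operators $R$ which shift $A$ by at most $CN$ and satisfy $\|RA^r\|\le N^C$. We have $S\tilde S=\tilde SS=I-(I-S)^r$. Since $\mathcal DS$ has order $-1$, we also have $\mathcal D\big((I-S)^r\big)\equiv0$. It follows that
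$$\mathcal DS\equiv US-SE,\qquad \mathcal D\tilde S\equiv E\tilde S-\tilde SU.$$

The bracket in (4.7) equals $X_0=S\Pi_n^\perp\tilde S+\Pi_n^\perp(I-S)^r$. Since $\mathcal D\Pi_n^\perp=0$ and $E$ commutes with $\Pi_n^\perp$,
$$\mathcal DX_0-[U,X_0]\equiv0.$$
By (4.7), both $X_0-\Pi_n^\perp$ and this expression are localised in $[n-CN,n+CN]$. The asserted bounds follow. $\square$

## 5. The inductive construction

We now prove Theorem 4.

### 5.1. The first stage

We begin with condition (iii). In the direction $(1,0)$, the derivative of $ja-mb$ is
$$-\frac j{n_0}-\kappa\Big(j-\frac{mn_0}\ell\Big).$$
As $\kappa$ is a quadratic irrational and $j\ne0$, its modulus is at least $cN^{-2}$ for $|j|,|m|\le N^2$. In the direction $(1,\kappa)$ the derivative is $-j/n_0$, and $b$ is constant. Summing over $(j,m)$, we find that on a real segment of length at most one in either direction,
$$|e^{iT(ja-mb)}-1|\ge2N^{-9}\quad\text{for all }0<|j|\le N^2,\ |m|\le N^2, \tag{5.1}$$
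outside a set of measure $CN^{-3}$. If $\rho$ is large, (5.1) at the centre of $\mathbb D$ implies (iii) on all of $\mathbb D$.

For order zero, choose a centre in $\frac12\mathbb U\times\{0\}$ satisfying (5.1), and set
$$Z_w=\psi_w-\mu^{-1}K^{-1}F(\psi_w).$$
By Lemma 6 and Proposition 3(a), $\mathcal R(Z_w)=O(\mu^{-1}+e^{-cN_0})$ in $C^r$. Conditions (i) and (ii) follow.

For the inductive step, write
$$N=N_k,\qquad N'=N_{k+1},\qquad \eta=\eta_k,\qquad M=\sqrt{N'},\qquad G=N'^\gamma,\qquad T'=PL'.$$

### 5.2. Selection and gluing of words

Consider case (A). To each $w\in\mathcal W$ assign the holomorphic map
$$\mathbb D\ni\varpi\longmapsto\big(Z_w(0),\dots,\partial_\tau^rZ_w(0),\,S_w(0)\big).$$
It is bounded by $N^C$ and takes values in a fixed normed space of dimension at most $CN^{17}$. We use the operator norm for the last entry.

On $\frac12\mathbb D$, this map is determined to accuracy $\eta^4$ by its Taylor polynomial of degree $CN^{1/4}$, which has at most $CN^{1/2}$ coefficients. Rescale $\mathbb D$ to unit radius and cover the range of each coefficient by balls of radius $\eta^4$. The number of resulting classes is at most
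$$\exp\big(CN^{17}\cdot N^{1/2}\cdot N^{1/4}\big)\le e^{N^{18}}.$$
Hence there is $\mathcal W^*\subset\mathcal W$, with $|\mathcal W^*|\ge e^{-N^{18}}|\mathcal W|$, on which these maps agree to accuracy $\eta^3$ throughout $\frac12\mathbb D$.

For $w,w'\in\mathcal W^*$ we then have
$$\|Z_w-Z_{w'}\|_{C^r([0,1])}\le C\eta. \tag{5.2}$$
To see this, apply Gronwall's inequality to the equation for the difference and to its first $r$ time derivatives. On frequencies at most $N$, the propagator $e^{-iD\tau}$ has norm at most $2$ for $|\tau|\le1$. The coefficients coming from $F$ are bounded by (ii). So the constant does not depend on $\mu$.

A *candidate* is any concatenation $w$ of $L'/L$ words $w^0,w^1,\dots$ of $\mathcal W^*$, indexed cyclically. Fix a smooth function $\varphi$ on $[0,\infty)$ which equals $1$ near $0$ and is supported in $[0,1)$. Define
$$\tilde Z=Z_{w^j}+\varphi(\tau-jT)\big(Z_{w^{j-1}}-Z_{w^j}\big)\qquad\text{on }[jT,(j+1)T].$$
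This function is smooth and $T'$-periodic. The operator $D$ commutes with $\varphi$, so (5.2) gives
$$\|\mathcal R(\tilde Z)\|_{C^r}\le C\eta\quad\text{on }\tfrac12\mathbb D. \tag{5.3}$$
By Proposition 3(b), $\psi_w$ is the concatenation of the $\psi_{w^j}$. Hence (ii), (5.2), (5.3) and Cauchy's estimates give (4.1) for $\tilde Z$.

We also glue the cut-offs. Let $n\ge M$, and let $X_j$ be the operator (4.7) for $w^j$. On $[jT,(j+1)T]$ put
$$X=X_j+\varphi(\tau-jT)\big(X_{j-1}(0)-X_j(0)\big).$$
This family is continuous and piecewise $C^1$. The added term has norm at most $N^C\eta^3$. For $n\le N'$, its commutator with $\Sigma\mathcal L$ is at most $\mu N'^C\eta^3\le4N'^C\eta$. Replacing $Z_{w^j}$ by $\tilde Z$ changes the commutator by at most $N^C\eta$.

Choose $\rho$ so large that the factors $N^C$ in Lemma 8 are less than $M/4$. Since $r=2\gamma+3$, the linearisation at $\tilde Z$ satisfies, for $M\le n\le N'$,
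$$\|X-\Pi_n^\perp\|\le1,\qquad \|[\Sigma\mathcal L,X]\|\le\frac1{MG}. \tag{5.4}$$
Both operators are localised in $(n-M/2,n+M/2)$.

In case (B), the candidates are the words of $\mathcal W$, and $\tilde Z=Z_w$. Then (4.1), (5.3) and (5.4) hold without any gluing.

### 5.3. Choice of parameters

In case (A), take the segment through the centre of $\mathbb D$ with direction $(1,0)$. In case (B), take the segment through $\varpi^*$ with direction $(1,\kappa)$. In both cases it can be chosen inside $\frac18\mathbb D$ with length at least $1/(16N')$.

Apply Lemma 7 to every candidate. By Markov's inequality, the set of points where its conclusion fails for more than a fraction $1/N'$ of the candidates has measure at most $N'^{-3}$. Condition (5.1), with $N'$ and $T'$, excludes a further set of measure $CN'^{-3}$.

Choose a point $\varpi'$ of the segment outside both sets. Let $\mathbb D'$ have centre $\varpi'$ and radius $N'^{-\rho}$. Let $\mathcal W'$ consist of the candidates for which
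$$\|(\Pi_{N'}\hat{\mathcal L}\Pi_{N'})^{-1}\|\le G\quad\text{at }\varpi'. \tag{5.5}$$
This gives the required bounds on $|\mathcal W'|$, condition (iii), and the statement about $b$ in case (B).

### 5.4. Bounds in weighted norms

Fix $w\in\mathcal W'$ and work first at $\varpi'$. Suppose that $h$ and $f$ have frequency at most $N'$ and that $\Pi_{N'}\hat{\mathcal L}h=f$.

For $1\le j<M$, use the cut-off $X$ with $n=(j+\frac12)M$. It commutes with $\Pi_{N'}$, and its products on both sides with the rank-two part of $\Sigma\hat{\mathcal L}$ vanish. Therefore
$$\Sigma\Pi_{N'}\hat{\mathcal L}Xh=X\Sigma f+[\Sigma\mathcal L,X]h.$$
By (5.4) and (5.5),
$$\|\Pi^\perp_{(j+1)M}h\|_{T'}\le\|Xh\|_{T'}\le2G\|\Pi^\perp_{jM}f\|_{T'}+M^{-1}\|\Pi_{jM}^\perp h\|_{T'}.$$
Multiply by $e^{j+1}$, take the maximum over $j$, and use $\|h\|_{T'}\le G\|f\|_{T'}$. The result is
$$\|e^{A/M}h\|_{T'}\le N'^C\|e^{A/M}f\|_{T'}. \tag{5.6}$$

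Put $\|h\|_*=\|e^{A/M}h\|_{C^r}$. A product of harmonics of frequencies $n$ and $n'$ has frequency at most $n+n'$. Hence
$$\|e^{A/M}(fg)\|\le N'^C\|e^{A/M}f\|\,\|e^{A/M}g\| \tag{5.7}$$
for functions of frequency at most $3N'$.

Since $D$ is self-adjoint, the equation $i\dot h-Dh=g$ implies $\sup_\tau\|h\|\le C(\|h\|_{T'}+\|g\|_{T'})$. The same holds with the weight $e^{A/M}$. The commutators of $\hat{\mathcal L}$ with $\partial_\tau$ involve only derivatives of $F'(\tilde Z)$ and of $\xi^0_j$. Differentiating the equation $r$ times and using (5.6), we obtain
$$\|(\Pi_{N'}\hat{\mathcal L}\Pi_{N'})^{-1}f\|_*\le N'^C\|f\|_*. \tag{5.8}$$

On $2\mathbb D'$, the operator differs from its value at $\varpi'$ by at most $N'^{C-\rho}$ in this norm. The exponents $C$ do not depend on $\rho$. So, for $\rho$ large, a Neumann series extends (5.8) to $2\mathbb D'$.

### 5.5. The correction and conclusion

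We look for $h$ of frequency at most $N'$ such that
$$\Pi_{N'}\mathcal R(\tilde Z+h)+\sum_j(h,\xi_j^0)\xi_j^0=0. \tag{5.9}$$
Equivalently,
$$h=(\Pi_{N'}\hat{\mathcal L}\Pi_{N'})^{-1}\Pi_{N'}\Big(-\mathcal R(\tilde Z)+F(\tilde Z+h)-F(\tilde Z)-F'(\tilde Z)h\Big).$$
The residual $\mathcal R(\tilde Z)$ has frequency at most $3N\le M$, so $\|\mathcal R(\tilde Z)\|_*\le C\eta$. By (5.7) and (5.8), the right side is a contraction of the ball $\|h\|_*\le\eta^{2/3}$. Its fixed point is analytic on $2\mathbb D'$, is smooth in $\tau$ by (5.9), and satisfies
$$\|h\|_*\le N'^C\eta.$$
Define the new function $Z_w=\tilde Z+h$. We check (i), (ii) and (iv).

*Condition (i).* Every smooth periodic $Z$ satisfies
$$(\mathcal R(Z),\dot Z)=(\mathcal R(Z),iJZ)=0.$$
For real parameters, pair (5.9) with $\dot Z_w$ and $iJZ_w$. These vectors have frequency at most $N'$ and are uniformly close to $\xi_1^0$ and $\xi_2^0$. It follows that $(h,\xi_j^0)=0$, and by analyticity this holds on all of $\mathbb D'$. Thus $\mathcal R(Z_w)=-\Pi^\perp_{N'}F(Z_w)$. Since $\|Z_w\|_*\le C$, (5.7) gives
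$$\|\mathcal R(Z_w)\|_{C^r}\le N'^Ce^{-M}\le\eta_{k+1}.$$

*Condition (ii).* On each block, the new function differs from the old one by at most $N'^C\eta$ in $C^r$, throughout $2\mathbb D'$. The difference has frequency at most $N'$. By Cauchy's estimates, the norms in (ii) increase by at most $N'^{s+C+\rho}\eta\le N'^s\eta^{1/2}$.

*Condition (iv).* Take $n=3M/2$ and $Y=I-X$. Then
$$Y=\Pi_{2M}Y\Pi_{2M},\qquad \Pi_MY=\Pi_M,\qquad \|Y\|\le2.$$
For any periodic $u$ we have $\Sigma\hat{\mathcal L}Yu=Y\Sigma\hat{\mathcal L}u-[\Sigma\mathcal L,X]u$. At $\tilde Z$ and $\varpi'$, (5.4) and (5.5) therefore give
$$\|\Pi_Mu\|_{T'}\le2G\|\Pi_{2M}\hat{\mathcal L}u\|_{T'}+M^{-1}\|u\|_{T'}.$$
Passing to $Z_w$ and to any real $\varpi\in\mathbb D'$ changes $\Pi_{2M}\hat{\mathcal L}$ by an operator of norm at most $N'^C(\eta+N'^{-\rho})$. For $\rho$ large, (iv) follows.

This proves Theorem 4, and with it Theorems 1 and 2. $\square$

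## Appendix A. The spaces $\mathfrak A_d$

Identify finite sums of spherical harmonics with harmonic polynomials on $\mathbb R^4$. Then $A=x\cdot\partial+1$. The fifteen operators
$$A,\qquad \partial_\alpha,\qquad x_\alpha\partial_\beta-x_\beta\partial_\alpha,\qquad \mathsf P_\alpha=2x_\alpha A-|x|^2\partial_\alpha$$
preserve harmonic polynomials and span the complexified conformal Lie algebra $\mathfrak g$. This algebra contains $J$.

Let $\mathfrak A_d$ be the span of all products of at most $d$ factors from $\mathfrak g\cup\{A^{-1}\}$. Clearly $\mathfrak A_d\mathfrak A_{d'}\subset\mathfrak A_{d+d'}$. On the sphere, multiplication by $x_\alpha$ equals $\frac12(\mathsf P_\alpha+\partial_\alpha)A^{-1}$. So multiplication by a polynomial of degree $d$ belongs to $\mathfrak A_{2d}$.

The algebra $\mathfrak g$ has a basis of joint eigenvectors of $[A,\cdot]$ and $[J,\cdot]$, with integer eigenvalues of modulus at most $1$ and $2$ respectively. This gives the decomposition into components used in Section 4.3.

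It remains to bound the dimension. On the subspace $A>d$, move every factor $A^{-1}$ in a product to the right. The product becomes a word of length at most $d$ in $\mathfrak g$, multiplied by at most $d$ factors $(A+j)^{-1}$ with $|j|\le d$. By the Poincaré–Birkhoff–Witt theorem, the words span a space of dimension at most $(d+1)^{15}$. By partial fractions, the rational functions span a space of dimension at most $1+d(2d+1)$.

Finally, the restrictions to $A\le d$ map into $A\le2d$, so they span a space of dimension at most $Cd^6$. Hence $\dim\mathfrak A_d\le Cd^{17}$.
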